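\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\nuovo}[1]{{\bfseries\upshape #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}

\title[Compact quotients of $\C$-convex domains]{Convex rescalings and compact
quotients of $\C$-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove that every Kobayashi hyperbolic $\C$-convex domain of dimension at
least two has a convex projective rescaling limit. No boundary regularity is
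assumed. We deduce that a hyperbolic $\C$-convex domain covering a compact
complex manifold is biholomorphic to a bounded symmetric domain.
\end{abstract}

\maketitle

\section{Introduction}

A domain in $\CP^n$ is $\C$-convex if it cuts every projective line in a
connected set with connected complement. This is the projectively invariant
substitute for convexity, and it is a much weaker condition. Lempert's elliptic
tubes \cite{Le2} over properly convex sets need not be convex, but Alessandrini
and Saracco \cite{AS} proved that they are $\C$-convex and complete hyperbolic.
Some bounded $\C$-convex domains are not even biholomorphic to convex ones
\cite{NPZ,PZ}.

The complexifications of convex real projective manifolds built in \cite{AS}
are quotients of $\C$-convex domains. They are never compact, and it is natural
to ask which $\C$-convex domains do have compact quotients. For convex domains
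this is answered by Frankel's theorem \cite{Fr}: a hyperbolic convex domain
covering a compact manifold is symmetric. The closest result we know for
$\C$-convex domains is due to Zimmer \cite{Z1}. He showed that a proper
$\C$-convex domain with a compact quotient is a ball, if the boundary is $C^1$
and the group acts by projective maps. Without convexity there are rigidity
theorems for bounded domains with $C^2$ boundary \cite{Wo,Ro}, with $C^{1,1}$
boundary \cite{Z2}, with suitable piecewise smooth boundary \cite{PW}, and for
semialgebraic domains \cite{OA}.

In this paper we extend Frankel's theorem to the whole class of $\C$-convex
domains: \emph{a Kobayashi hyperbolic $\C$-convex domain covering a compact
complex manifold is biholomorphic to a bounded symmetric domain} (theorem
\ref{thm:symmetric}). The boundary is arbitrary and the group acts by arbitrary
biholomorphisms. This comes from a structure theorem in which no group appears:
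\emph{if $n\geq2$, every hyperbolic $\C$-convex domain in $\CP^n$ has a
projective rescaling limit which is convex and invariant under a one-parameter
group of translations} (theorem \ref{thm:main}). The structure theorem is false
in dimension one, where $\C$-convexity is just simple connectivity. So its
proof has to extract regularity from the way in which different line sections
fit together.

Section \ref{sec:prelim} recalls dual complements, defines rescaling limits,
and divides $\C$-convex domains into two classes, according to whether or not
their line sections have arbitrarily thin necks.

In section \ref{sec:necks} we treat domains with thin necks. A neck gives a
limit whose dual is disconnected by a complex hyperplane. We show that the two
pieces satisfy an angle inequality, which becomes translation invariance after
two more rescalings.

In section \ref{sec:strict} we show that, if there are no thin necks, all
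limits are strictly $\C$-convex in a strong sense. In section
\ref{sec:extremal} we use this to rescale the Siciak extremal function of the
dual complement. The Cauchy--Fantappi\`e formula and an estimate for the
Bergman kernel produce a limit which is harmonic in one direction. A Liouville
argument then shows that the limit domain is convex.

In section \ref{sec:quotients} we put the two cases together and apply them to
compact quotients.

\section{Dual complements and rescaling limits}\label{sec:prelim}

Let $E=\C^{n+1}$, $\pro=\pro(E)$ and $\pro^*=\pro(E^*)$. A point of $\pro^*$ is
identified with a hyperplane of $\pro$, and $\ann(y)\subset\pro^*$ is the set
of hyperplanes through $y\in\pro$. We use the same letter for a point and for a
vector representing it. The \nuovo{dual complement} $S^*$ of a subset $S$ of
$\pro$ or $\pro^*$ is the set of hyperplanes missing $S$. A set \nuovo{spans}
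if it lies in no hyperplane. It is \nuovo{connected along lines} if its
intersection with every projective line is connected. We pass to subsequences
without further notice, and $\Log$, $\Arg$ denote principal values.

\begin{theorem}\label{thm:known}
Let $\Omega\subsetneq\pro$ be a $\C$-convex domain and $K=\Omega^*$. Then
$\Omega$ is simply connected, $K$ is nonempty, compact and connected along
lines, and $\Omega=K^*$. For $H\in K$ the following are equivalent: $K$ spans;
$\Omega\subset\pro\setminus H$ contains no complex affine line; $\Omega$ is
Kobayashi hyperbolic. In this case $\Omega$ is taut and hyperconvex.
\end{theorem}
\begin{proof}
See \cite[ch.~2]{APS} and \cite[thm.~1]{NS}.
\end{proof}

Until the end of section \ref{sec:extremal}, $n\geq2$, $\Omega\subset\pro$ is a
hyperbolic $\C$-convex domain and $K=\Omega^*$.

A \nuovo{limit} of $K$ is a Hausdorff limit $K'$ of a sequence $g_jK$, with
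$g_j\in PGL(E)$. Equivalently, it is a limit of $K$ read in a sequence of bases
of $E$. It is \nuovo{proper} if it spans and $(K')^*\neq\emptyset$. A
\nuovo{rescaling limit} of $\Omega$ is a connected component of $(K')^*$, with
$K'$ proper. Each of its compact subsets lies in $g_j\Omega$ for large $j$.

\begin{lemma}\label{lem:lines}
The class of compact sets connected along lines is closed under Hausdorff
limits, and under linear projections with center outside the set. If $Y$ is in
this class and $\zeta,\gamma\in Y$ are independent, there is an unbounded
connected set $S\subset\C$ with $0\in S$ and $\zeta+s\gamma\in Y$ for $s\in S$.
\end{lemma}
\begin{proof}
The condition says that any two points lie in a collinear subcontinuum. This
passes to limits and to images. For the last statement, recall that if a point
is removed from a continuum, it lies in the closure of every remaining
component.
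\end{proof}

A family of vectors $e_i$ is \nuovo{$C$-good} for a norm $N$ if
$C^{-1}|x|\leq N(\sum x_ie_i)\leq C|x|$ for all $x$. Since $N$ is within a
dimensional factor of a Hermitian norm, a $C$-good family extends to a
$C'$-good basis, with $C'=C'(C,n)$. We say \nuovo{good} when the constant is
uniform. For a vector $o\in\Omega$ put
$$N_o(x)=\max_{\zeta\in K}|\zeta(x)/\zeta(o)|.$$
This norm is closely related to the complex Hilbert metric of \cite{Du,Z1}.
The next lemma is a dual form of Frankel's normalization \cite{Fr,Fr2}.

\begin{lemma}\label{lem:good}
Let $o_j\in\Omega$, and read $K$ in good bases for the norms $N_{o_j}$. Then
any limit $K'$ is proper, and $|\zeta|\leq C|\zeta(o)|$ on $K'$, where
$o=\lim o_j$.
\end{lemma}
\begin{proof}
Normalize the elements of $K$ by $\zeta(o_j)=1$. They are uniformly bounded,
and for every unit vector $x$ one of them satisfies $|\zeta(x)|\geq1/C$. Both
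facts pass to the limit.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $K'$ be a proper limit, $\gamma\in K'$ and $y\in\gamma$. Suppose that
$\zeta+t\gamma\in K'$ whenever $\zeta\in K'$, $\zeta(y)=1$ and $t\in\R$. Then,
in the chart $\{\gamma=1\}$, every component $\Omega'$ of $(K')^*$ is convex,
contains no complex line, and is invariant under $z\mapsto z+ty$, $t\in\R$.
\end{lemma}
\begin{proof}
The invariance is clear. If $\zeta\in K'$ and $\zeta(y)=1$, then $\Im\zeta$ has
no zero on $\Omega'$, hence none on its convex hull, which is open. By lemma
\ref{lem:lines}, every element of $K'\cap\ann(y)$ is a limit of elements of
$K'\setminus\ann(y)$, so it also misses the convex hull. Thus the convex hull
lies in $(K')^*$ and equals $\Omega'$. The point at infinity of a complex line
in $\Omega'$ would lie on all elements of $K'$, which spans.
\end{proof}

For $z,z'\in\Omega$ and $\zeta,\zeta'\in K$ define
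$$[z,z';\zeta,\zeta']=\int_{z'}^{z}d\log(\zeta/\zeta'),$$
along any path in $\Omega$. This is a continuous logarithm of the cross ratio
$\zeta(z)\zeta'(z')/(\zeta(z')\zeta'(z))$, and it is additive in each pair. If
the cross ratio is $1$ and $z\neq z'$, then $\zeta/\zeta'$ is constant on the
line through $z,z'$. Integrating inside that line we get
$[z,z';\zeta,\zeta']=0$. By compactness of $K$,
$$m(z,z')=\min\bigl\{\,\bigl|[z,z';\zeta,\zeta']-2\pi ik\bigr| \ :\
\zeta,\zeta'\in K,\ k\in\mathbb Z\setminus\{0\}\bigr\}>0.$$
We say that $\Omega$ has \nuovo{thin necks} if $\inf m(z,z')=0$. The opposite
condition is in the spirit of Ahlfors' characterization of quasidiscs, required
uniformly of all line sections.

\section{Domains with thin necks}\label{sec:necks}

We first work in dimension two. A \nuovo{planar limit} is a Hausdorff limit in
$(\CP^2)^*$ of sets $\{\zeta\circ\iota_j:\zeta\in K\}$, where the
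$\iota_j:\C^3\to E$ are linear injections whose images meet $\Omega$. Planar
limits are connected along lines. Their class is closed under projective maps
and Hausdorff limits.

Let $(w,x)$ be affine coordinates on $\CP^2$, and let $y$ be the point at
infinity of the $x$-axis. The lines through $y$ are the lines $\{w=c\}$, where
$c=\infty$ stands for the line at infinity. Every other line is the graph
$x=\lambda(w)$ of an affine function, and we identify it with
$\lambda\in\C^2$. A planar limit $\Sigma$ is \nuovo{split} if
\begin{enumerate}
\item $\Sigma$ spans, and $\Gamma=\{c:\{w=c\}\in\Sigma\}$ contains $\infty$ and
is not all of $\CP^1$;
\item the set of graphs in $\Sigma$ is the disjoint union of two nonempty
closed sets $\Sigma_+,\Sigma_-\subset\C^2$.
\end{enumerate}
Put $\gamma_c=w-c$ and $\gamma_\infty=1$. Since $\Sigma$ is connected along
lines, we have:
\begin{itemize}
\item[(P)] If $\lambda\in\Sigma_+$ and $\lambda'\in\Sigma_-$, the zero of
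$\lambda-\lambda'$ (which is $\infty$ if this function is constant) lies in
$\Gamma$.
\item[(J)] If $\lambda\in\Sigma_\pm$ and $c\in\Gamma$, there is an unbounded
connected set $S\ni0$ with $\lambda+s\gamma_c\in\Sigma_\pm$ for $s\in S$.
\end{itemize}
The set $\Gamma$ is a continuum. It is not a single point, otherwise by (P)
$\Sigma$ would lie in a pencil. The components of $\C\setminus\Gamma$ are
simply connected. By (P), for $w\notin\Gamma$,
\begin{equation}\label{eq:slope}
|\mathrm{slope}(\lambda-\lambda')|\leq
|\lambda(w)-\lambda'(w)|/\dist(w,\Gamma).
\end{equation}
So evaluation at $w$ is proper on $\Sigma_\pm$, locally uniformly in $w$, and
the sets $E^\pm_w=\{\lambda(w):\lambda\in\Sigma_\pm\}$ are closed and disjoint.

\begin{lemma}\label{lem:split}
If $\Omega$ has thin necks, there is a split planar limit with elements
$\lambda_0\in\Sigma_+$, $\lambda_0'\in\Sigma_-$ whose difference is constant.
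\end{lemma}
\begin{proof}
Take a sequence of pairs $z,z'$ with $m=m(z,z')\to0$, the minimum being
attained at $(\zeta^-,\zeta^+,k)$. Normalize $\zeta(z')=1$ for $\zeta\in K$,
and scale $z$ so that $\zeta^+(z)=1$. Put $e_0=z'$ and $e_1=(z-z')/m$. For the
norm
$$N(x)=\max_{\zeta\in K}|\zeta(x)|/\max(1,|\zeta(e_1)|)$$
choose a unit vector $e_2$ at distance $1$ from the span of $e_0,e_1$. Let
$\Sigma$ be a planar limit in the coordinates $\zeta_i=\zeta(e_i)$, and let
$y=e_0$.

For $|\zeta_1|\leq m^{-1/2}$ we have
$$[z,z';\zeta,\zeta^+]=\Log(1+m\zeta_1)+2\pi i\,k(\zeta),\qquad
k(\zeta)\in\mathbb Z.$$
Here $\zeta_1^+=0$ and $k(\zeta^+)=0$, while $|\zeta_1^-|\to1$ and
$k(\zeta^-)=k\neq0$. By the definition of $m$, two points with different values
of $k(\cdot)$ have $\zeta_1$-coordinates at distance at least $1-o(1)$. Also
$|\zeta_2|\leq\max(|\zeta_0|,|\zeta_1|)$. So the limits of $\{k(\cdot)=0\}$ and
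$\{k(\cdot)\neq0\}$ divide $\Sigma\setminus\ann(y)$ into two disjoint nonempty
closed sets $\Sigma_\pm$, and the line $(0,0,1)$ through $y$ is not in
$\Sigma$.

If $\Sigma$ annihilates $x=\sum x_ie_i$, then $N(x)\to0$, so $x_2=0$.
Evaluating $\zeta^\pm$ gives $x=0$. Hence $\Sigma$ spans. Finally choose
$\lambda_0\in\Sigma_+$, $\lambda_0'\in\Sigma_-$. The line through $y$ in their
pencil belongs to $\Sigma$, and we take it as the line at infinity.
\end{proof}

\begin{lemma}\label{lem:angle}
Let $\Sigma$ be as in lemma \ref{lem:split}, and let $U$ be a component of
$\C\setminus\Gamma$. The splitting can be chosen, keeping
$\lambda_0\in\Sigma_+$ and $\lambda'_0\in\Sigma_-$, so that there is a
continuous branch $\theta(\lambda,\lambda',w)$ of
$\arg(\lambda(w)-\lambda'(w))$ on $\Sigma_+\times\Sigma_-\times U$ whose
oscillation, for every fixed $w$, is at most $\pi$.
\end{lemma}
\begin{proof}
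\emph{The branch.} Fix $w_0\in U$, and a smooth function on $\C$ equal to $0$
on $E^+_{w_0}$ and to $1$ on $E^-_{w_0}$. Some component of a regular
intermediate level set separates $\lambda_0(w_0)$ from $\lambda_0'(w_0)$. By
(J) both points lie in unbounded connected sets missing this component. So it
is a properly embedded line, and its sides $Y_\pm$ are simply connected.
Redefine $\Sigma_\pm$ by the condition $\lambda(w_0)\in Y_\pm$. A branch of
$\arg(x-x')$ on $Y_+\times Y_-$ defines $\theta$ at $w_0$, and we continue it
to $U$.

For fixed $\lambda',\lambda''\in\Sigma_-$ and $w\in U$,
\begin{equation}\label{eq:infinity}
\theta(\lambda,\lambda',w)-\theta(\lambda,\lambda'',w)\to0
\quad\text{as }\lambda\to\infty\text{ in }\Sigma_+.
\end{equation}
At $w_0$ this is seen by joining $\lambda'(w_0)$ to $\lambda''(w_0)$ in $Y_-$.
It follows at $w$, because $(\lambda-\lambda')/(\lambda-\lambda'')\to1$
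uniformly on a path from $w_0$ to $w$.

\emph{One line fixed.} We claim that
$\varphi=\theta(\lambda,\lambda',\cdot)-\theta(\lambda,\lambda'',\cdot)\leq\pi$
on $U$. Suppose that $\varphi(w_1)>\pi$. Then there are a round disc
$D\subset U$ of the sphere with $\inf_D\varphi>\pi$, and a point
$c\in\partial D\cap\Gamma$ which is not a zero of $\lambda-\lambda'$ or of
$\lambda-\lambda''$. Indeed, let $R=(\lambda-\lambda')/(\lambda-\lambda'')$. If
$R$ is not constant, use it as a coordinate, and rotate a small disc around
$R(w_1)$ counterclockwise about $0$ until it first touches $\partial U$. This
must happen, since $\arg R$ has a branch on $U$. If $R$ is constant, so is
$\varphi$, and it suffices to note that the points touched by discs in $U$ are
dense in $\partial U$.

Let $t$ be a M\"obius coordinate with $D=\{\Re t>0\}$ and $t(c)=\infty$. Then
$$(\lambda-\lambda')/\gamma_c=x't+\alpha',\qquad
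(\lambda-\lambda'')/\gamma_c=x''t+\alpha'',\qquad x'x''\neq0.$$
Let $S$ be given by (J) for $\lambda$ and $c$, and put
$\lambda_s=\lambda+s\gamma_c$. By (P), for $s\in S$ the functions
$t+(\alpha'+s)/x'$ and $t+(\alpha''+s)/x''$ have no zeros in $D$, so their real
parts are positive there. On the connected set $S\times D$ we get
$$\theta(\lambda_s,\lambda',\cdot)-\theta(\lambda_s,\lambda'',\cdot)
=\varphi_*+\Arg\Bigl(t+\frac{\alpha'+s}{x'}\Bigr)
-\Arg\Bigl(t+\frac{\alpha''+s}{x''}\Bigr)$$
with $\varphi_*$ constant. Taking $s=0$ and $t\to+\infty$ gives
$\varphi_*>\pi$. Fixing $t$ and letting $s\to\infty$ gives $\varphi_*\leq\pi$,
by \eqref{eq:infinity}. This proves the claim. The same holds with $\Sigma_+$
and $\Sigma_-$ exchanged.

\emph{Both lines moving.} Fix $w$, $\lambda_1,\lambda_2\in\Sigma_+$ and
$\lambda_1',\lambda_2'\in\Sigma_-$. Let $d_{ij}=\lambda_i(w)-\lambda_j'(w)$,
with arguments $\theta_{ij}$. By the claim, the $\theta_{ij}$ in one row or
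column differ by at most $\pi$. Suppose that $\theta_{22}-\theta_{11}>\pi$.
This difference is at most $2\pi$, and
$\theta_{12},\theta_{21}\in[\theta_{22}-\pi,\theta_{11}+\pi]$. If
$\mu=(\theta_{11}+\theta_{22})/2$, then $\Re(e^{-i\mu}d_{ij})$ is negative for
$i=j$ and positive for $i\neq j$. This contradicts
$d_{11}+d_{22}=d_{12}+d_{21}$.
\end{proof}

\begin{lemma}\label{lem:zoom}
Let $\Sigma$ be split, $w_k\in\C\setminus\Gamma$, and $\rho_k\in\C$ with
$|\rho_k|=\dist(w_k,\Gamma)$. There are $\tau_k>0$ and affine functions
$\ell_k$ such that, in the coordinates
$$\bigl((w-w_k)/\rho_k,\ (x-\ell_k(w))/\tau_k\bigr),$$
$\Sigma$ subconverges to a split set, none of whose lines contains the origin.
The sets $\Sigma_\pm$ and $\Gamma$ of the limit are the limits of the
corresponding sets.
\end{lemma}
\begin{proof}
Write $E^\pm=E^\pm_{w_k}$ and $d=\dist(\cdot,E^-)$, and let $k\geq2$. We use
the standard point picking argument. There is $x^+\in E^+$ such that
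$d\geq d(x^+)/2$ at all points of $E^+$ within distance $kd(x^+)$ of $x^+$.
Otherwise we would get a Cauchy sequence in $E^+$ along which $d\to0$. Let
$\tau_k=d(x^+)=|x^+-x^-|$ with $x^-\in E^-$. Let $x_*\in[x^+,x^-]$ be
equidistant from $E^+$ and $E^-$. The common distance is at least $\tau_k/4$.
Choose $\lambda^\pm\in\Sigma_\pm$ with $\lambda^\pm(w_k)=x^\pm$, and put
$\ell_k=\lambda^+-x^++x_*$.

In the new coordinates $\lambda^+$ is bounded in $\C^2$, and so is $\lambda^-$
by \eqref{eq:slope}. So $\Sigma_\pm$ have nonempty limits. Their values at $0$
are at distance at least $1/2$ from each other, and at least $1/4$ from $0$. If
a sequence of graphs converges to $\{w=c\}$, apply (P) to these graphs and
$\lambda^-$ or $\lambda^+$. It follows that $c$ is in the limit of the sets
$\Gamma$. This limit misses the unit disc, and contains $\infty$ and a point of
the unit circle. So the limit of $\Sigma$ contains a graph and two lines
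through $y$, and it spans.
\end{proof}

\begin{proposition}\label{prop:flat}
If $\Omega$ has thin necks, there is a split planar limit $\Sigma$ with
$\Sigma^*\neq\emptyset$ and $\R\subset\Gamma$, such that the slopes are real
and nonnegative on $\Sigma_+$, and real and nonpositive on $\Sigma_-$.
\end{proposition}
\begin{proof}
Start from lemma \ref{lem:angle}. As $\theta(\lambda_0,\lambda_0',\cdot)$ is
constant, $M=\sup\theta$ is finite. Choose $\lambda_k,\lambda_k',w_k$ with
$\theta(\lambda_k,\lambda_k',w_k)\to M$, and apply lemma \ref{lem:zoom} at the
points $w_k$. Let now $U$ denote the component containing $0$ of the complement
of the limit $\Gamma$. By Harnack's inequality, the rescaled nonnegative
harmonic functions $M-\theta(\lambda_k,\lambda_k',\cdot)$ tend to $0$ locally
uniformly on $U$. So all values of $\theta$ lie in $[M-\pi-o(1),M]$ on compact
subsets of $U$. After multiplying $x$ by a constant, the limit satisfies
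\begin{equation}\label{eq:half}
\Im(\lambda-\lambda')\geq0\ \text{ on }U,\qquad
\lambda\in\Sigma_+,\ \lambda'\in\Sigma_-.
\end{equation}

For a finite point $c\in\partial U$, (J) and \eqref{eq:half} give a unit number
$\sigma$ with $\Im(\sigma(w-c))\geq0$ on $U$. Thus $U$ has a supporting line at
each boundary point, and it is convex. Choose $c\in\partial U$ touched by a
disc in $U$, and apply lemma \ref{lem:zoom} again, with $w_k\to c$ along the
radius of the disc. The rescalings of $U$ converge to a half-plane. After an
affine change of $w$ it is the upper half-plane, $\R\subset\Gamma$, and
\eqref{eq:half} still holds. Hence every $\lambda-\lambda'$ has real
nonnegative slope. Subtracting a suitable multiple of $w$ from $x$ gives the
statement.
\end{proof}

\begin{theorem}\label{thm:necks}
If $\Omega$ has thin necks, some proper limit of $K$ satisfies the hypothesis
of lemma \ref{lem:convex}.
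\end{theorem}
\begin{proof}
Let $\Sigma$ be given by proposition \ref{prop:flat}, with embeddings
$\iota_j$, and let $o\in\Sigma^*$. For large $j$ we have
$o_j=\iota_j(o)\in\Omega$. Since $\Sigma$ spans, $N_{o_j}\circ\iota_j$
converges to a norm on $\C^3$. So the image of the standard basis is good for
$N_{o_j}$, and we extend it to a good basis of $E$. Lemma \ref{lem:good} gives
a proper limit $K'$, whose restriction to $\C^3$ is $\Sigma$, and such that
\begin{equation}\label{eq:bound}
|\zeta|\leq C|\zeta(o)|,\qquad\zeta\in K'.
\end{equation}
Let $K'_\pm$ be the set of linear forms in $K'$ restricting to
$\lambda(w)-x$, with $\lambda\in\Sigma_\pm$. For a suitable vector $y$, these
two closed sets form a partition of $\{\zeta\in K':\zeta(y)=1\}$.

For $c\in\R$ choose $\tilde\gamma_c\in K'$ restricting to $w-c$. Let
$\zeta\in K'_+$ have slope $\alpha$. By lemma \ref{lem:lines},
$\zeta+s\tilde\gamma_c\in K'_+$ for $s$ in an unbounded connected set
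containing $0$. As $\alpha+s$ is real and nonnegative, this set contains
$[0,\infty)$. By \eqref{eq:bound}, $\tilde\gamma_c/|c|$ subconverges, as
$c\to\mp\infty$, to forms $\gamma^\pm\in K'$ restricting to the constants
$\pm1$. Hence $K'_++s\gamma^\pm\subset K'_+$ for $s\geq0$. In particular
$\zeta+s(\gamma^++\gamma^-)\in K'$ for all $s\geq0$. These forms have the same
value at $o$, so \eqref{eq:bound} forces $\gamma^-=-\gamma^+$. Thus $K'_+$ is
invariant under addition of real multiples of $\gamma=\gamma^+$. The same
argument, with $s\leq0$, applies to $K'_-$. Finally $\gamma(y)=0$.
\end{proof}

\section{Strict $\C$-convexity in the absence of thin necks}\label{sec:strict}

In this section and the next, $\Omega$ has no thin necks. A \nuovo{limit pair}
$(X,K')$ is a Hausdorff limit of $(g_j\overline\Omega,g_jK)$. It is
\nuovo{spanning} if both sets span. Limits of projective images of a limit pair
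are limit pairs. The good bases of lemma \ref{lem:good} give spanning pairs,
because $\Omega$ contains the open unit ball of $N_o$ centered at $o$.

\begin{lemma}\label{lem:fat}
There is $\kappa\in(0,1/2)$ with the following property. Let $(X,K')$ be
$(\Omega,K)$ or a limit pair, and let $\zeta,\zeta'\in K'$ be independent
vectors. Every loop in $\C\setminus\{0\}$ with winding number one contains a
point $t$ such that
\begin{enumerate}
\item[(a)] $\zeta+s\zeta'\in K'$ whenever $|s-t|\leq\kappa|t|$;
\item[(b)] $|\zeta(y)+t\zeta'(y)|\geq\kappa|t||\zeta'(y)|$ for all $y\in X$.
\end{enumerate}
The same holds with $X$ and $K'$ exchanged.
\end{lemma}
\begin{proof}
It is enough to prove (a) for $(\Omega,K)$: then (b) follows, and both
statements are projectively invariant and pass to limits. Suppose that (a)
fails at all points of the loop, and let $t_0,\dots,t_N=t_0$ be a fine
subdivision. There are $z_i\in\Omega$, with $z_N=z_0$, such that
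$s_i=-\zeta(z_i)/\zeta'(z_i)$ is within $\kappa|t_i|$ of $t_i$. For small
$\kappa$ we have $|\Log(s_{i+1}/s_i)|<\inf m$, so that
$[z_{i+1},z_i;\zeta,\zeta']=\Log(s_{i+1}/s_i)$. Summing over $i$ gives
$0=2\pi i$, a contradiction. The exchanged statement is proved in the same way,
using $\Omega=K^*$ and additivity in the second pair.
\end{proof}

By (b), a line on which two elements of $K'$ have independent restrictions is
not contained in $X$. By (a), used with small circles, a line section of $X$ or
$K'$ with more than one point has no isolated points.

\begin{lemma}\label{lem:plane}
Let $S\subset\C$ be closed, and let $s_0\in S$ be a non-isolated point on the
boundary of an open disc missing $S$. For every $\eta>0$ and either sign, there
are points $s_1\in\partial S\setminus\{s_0\}$, arbitrarily near $s_0$, such
that
$$|t|\leq1,\ \ s_0+t(s_1-s_0)\in S\quad\Longrightarrow\quad\pm\Im t\leq\eta.$$
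\end{lemma}
\begin{proof}
After a rotation, the limit arguments of $s-s_0$, as $s\to s_0$ in $S$, form a
nonempty compact subset of $[0,\pi]$. Its maximum and its minimum are also
limit arguments of points of $\partial S$, as one sees by rotating points of
$S$ about $s_0$ until they reach $\partial S$. Choose $s_1$ near $s_0$ with
argument close to the maximum or to the minimum.
\end{proof}

The next proof is related to the fact that a product of planar sets is
$\C$-convex only for convex factors, apart from trivial cases (see \cite{APS}).

\begin{proposition}\label{prop:strict}
If $(X,K')$ is a spanning limit pair, every $\zeta\in K'$ contains at most one
point of $X$, and every $y\in X$ lies on at most one element of $K'$.
\end{proposition}
\begin{proof}
We use only lemma \ref{lem:fat}, which is symmetric, so it is enough to prove
the first statement. Suppose that a line $L\subset\zeta$ contains two points of
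$X$. Choose $o\in X\setminus\zeta$. Let $T_r$ be the identity on $\ker\zeta$
and multiply $o$ by $r$. Let $(X_0,K_0)$ be a limit of $T_r(X,K')$ as
$r\to\infty$. Then $X_0$ contains $o$ and $X\cap\zeta$, and it is contained in
the cone with vertex $o$ over $X\cap\zeta$.

No line joining $o$ to a point $y\in\zeta$ is contained in $X_0$. Indeed,
choose $\zeta'\in K'$ with $\zeta'(y)\neq0$. By lemma \ref{lem:fat},
$\zeta+(t_r/r)\zeta'\in K'$ for some $|t_r|=1$. In the limit we get an element
of $K_0$ not containing $y$, while $\zeta\in K_0$ contains $y$ and not $o$.
Also $L\not\subset X$, since $K'$ spans.

Choose affine coordinates $(x,c)$ in the plane spanned by $L$ and $o$, such
that $L=\{x=0\}$, $o$ is the point at infinity of the $x$-axis, and
$\Gamma=X\cap L$ is a compact subset of $\C$. Let $A_c=\{x:(x,c)\in X_0\}$.
This set is empty for $c\notin\Gamma$. For $c\in\Gamma$ it is a nonempty proper
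closed subset of $\C$. Neither $\Gamma$ nor $A_c$ has isolated points. The
functions $c\mapsto\dist(q,A_c)$, $q\in\mathbb Q+i\mathbb Q$, are lower
semicontinuous on $\partial\Gamma$. By Baire's theorem they have a common point
of continuity $c_0$.

Fix $\eta<\kappa/8$. By lemma \ref{lem:plane} there are $a\neq a'$ in $A_{c_0}$
such that $|t|\leq1$ and $a+t(a'-a)\in A_{c_0}$ imply $\Im t\geq-\eta$. The
points touched by exterior discs are dense in $\partial\Gamma$. So there are
also $c_k\neq c_k'$ in $\partial\Gamma$, tending to $c_0$, such that $|t|\leq1$
and $c_k+t(c_k'-c_k)\in\Gamma$ imply $\Im t\leq\eta$. By the choice of $c_0$
there are points $P_k=(a_k,c_k)$ and $P_k'=(a_k',c_k')$ in $X_0$, with
$a_k\to a$ and $a_k'\to a'$.

Apply lemma \ref{lem:fat}(a) to the vectors $(1,P_k)$, $(1,P_k')$ and the
circle $|s|=1/4$, and put $t=s/(1+s)$. We find that $P_k+t(P_k'-P_k)\in X_0$
for all $t$ in a disc of radius $\kappa/8$ inside the unit disc. On a limit of
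these discs we have $|\Im t|\leq\eta$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:bounded}
$K$ has an interior point, so $\Omega$ is bounded in an affine chart.
\end{corollary}
\begin{proof}
Take $\zeta\neq\zeta'$ in $K$, and $t$ as in lemma \ref{lem:fat}. By (b), a
point of $\overline\Omega$ on $\zeta+t\zeta'$ would lie on both $\zeta$ and
$\zeta'$. So $\zeta+t\zeta'$ misses $\overline\Omega$.
\end{proof}

\begin{corollary}\label{cor:rank}
Suppose that in two sequences of bases $(\overline\Omega,K)$ converges to
spanning pairs $(X_1,K_1)$ and $(X_2,K_2)$. Let $g_j$ convert the first
coordinates into the second, and assume
$$\|g_j\|\|g_j^{-1}\|\to\infty,\qquad g_j/\|g_j\|\to A,\qquad
g_j^{-1}/\|g_j^{-1}\|\to A'.$$
Then the images of $A$ and $A'$ are single points $y_2\in X_2$ and
$y_1\in X_1$. Moreover $\ker A\in K_1$ and $X_1\cap\ker A=\{y_1\}$.
\end{corollary}
\begin{proof}
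We have $AA'=A'A=0$ and $A(X_1\setminus\ker A)\subset X_2$. Choose
$\zeta\in K_1$ with $\zeta\circ A'\neq0$. Then $\zeta\circ A'\in K_2$, and it
contains the image of $A$. By proposition \ref{prop:strict},
$A(X_1\setminus\ker A)$ is a single point. As $X_1$ spans, $A$ has rank one. By
symmetry so has $A'$, and $\ker A'=\zeta\circ A'\in K_2$. Likewise
$\ker A\in K_1$. It contains $y_1$, hence no other point of $X_1$.
\end{proof}

\section{Rescaling of the extremal function}\label{sec:extremal}

By corollary \ref{cor:bounded} we may assume that $\Omega$ is a bounded domain
in $\C^n$ containing $0$. We identify $z\in\C^n$ with $(1,z)\in E$, and we put
$p=(1,0)$ and $H(x_0,x')=x_0$. The chart
$$\A=\{\zeta:\zeta(p)=1\}=\{x_0-a\cdot x':a\in\C^n\}$$
has origin $H$, and $K$ is a compact subset of $\A$ with interior points. For
$z\in\Omega$ put
$$\delta(z)=\min_{\zeta\in K}|\zeta(z)|,\qquad u(z)=z/\delta(z)\in E,\qquad
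\|\cdot\|_z=N_{u(z)},$$
and let $\zeta_z\in K$ attain the minimum. The dual norm is also written
$\|\cdot\|_z$. For $\zeta\in K$ we have $\|\zeta\|_z=|\zeta(u(z))|$. Thus
$$\|p\|_z=\|u(z)\|_z=\|\zeta_z\|_z=1,\qquad\|H\|_z=1/\delta(z).$$
We say that $z,z'$ are \nuovo{$D$-close} if their norms agree up to the factor
$D$. Define
\begin{align*}
B(z)&=\{z'\in\C^n:\|z'-z\|_z<\delta(z)/10\}\subset\Omega,\\
\sigma(z)&=1/\mathrm{vol}\{x\in\ker H:\|x\|_z<1\}
=10^{-2n}\,\delta(z)^{2n}/\mathrm{vol}\,B(z),\\
Q_R(z)&=\{\zeta\in\A:\|\zeta\|_z\leq R\},\\
S_R(z)&=\{\zeta\in Q_R(z):\|\zeta-\zeta'\|_z\geq1/R\text{ for all }
\zeta'\in K\}.
\end{align*}
The condition $z'\in B(z)$ means that $|\zeta(z')/\zeta(z)-1|<1/10$ for all
$\zeta\in K$, and it implies that $z,z'$ are $5/4$-close. For $D$-close points,
the values of $\delta$ and of $\sigma$ are comparable. Since
$\|x\|_z\leq C|x|$, for fixed $R$ all the sets $Q_R(z)$ lie in one bounded
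subset of $\A$.

Let $Z\subset\Omega$ be a maximal $1/100$-separated set for the metric
$\max_{\zeta\in K}|[z,z';\zeta,H]|$. For distinct $z,z'\in Z$ we have
$\|u(z)-u(z')\|_z>10^{-3}$. Otherwise the ratios $\zeta(u(z'))/\zeta(u(z))$,
including the one for $\zeta=H$, would be within $10^{-3}$ of $1$, and $z,z'$
would not be separated. By packing in a ball of $E$,
\begin{equation}\label{eq:count}
\text{the number of points of $Z$ which are $D$-close to a given point is at
most $C(D)$.}
\end{equation}
In particular the sets $B(z)$, $z\in Z$, have bounded overlap, and only
finitely many $z\in Z$ have $\delta(z)$ above a given positive number. The sets
$B(z)$, shrunk by the factor $1/4$, still cover $\Omega$. So there is a smooth
partition of unity $(\psi_z)_{z\in Z}$ subordinate to the $B(z)$, with
$|d\psi_z(x)|\leq C\|x\|_z/\delta(z)$.

\begin{lemma}\label{lem:parent}
There are $R_0\geq6$, $\delta_0>0$ and $D$ such that every $z\in Z$ with
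$\delta(z)<\delta_0$ is $D$-close to a point $z^+\in Z$ with
$$\delta(z^+)\geq2\delta(z),\qquad Q_{2R}(z)\subset Q_R(z^+)\quad
\text{for all }R\geq R_0.$$
\end{lemma}
\begin{proof}
Let $\Lambda\geq2$, $\delta=\delta(z)\leq1/\Lambda$ and $u=u(z)$. By lemma
\ref{lem:fat} there is $t$ with $|t|=\Lambda$ such that $w=u+tp$ represents a
point $z'\in\Omega$, and
$$\mu=\min_{\zeta\in K}|\zeta(w)|\in[\kappa\Lambda,2\Lambda].$$
Then $\|\cdot\|_{z'}=\mu N_w$, and
$\kappa/2\leq|\zeta(w)/\zeta(u)|\leq2\Lambda$ on $K$. Therefore
$$\tfrac\kappa2\|x\|_z\leq\|x\|_{z'}\leq\tfrac{4\Lambda}\kappa\|x\|_z
\ \ (x\in E),\qquad\|\zeta_z\|_{z'}\leq\tfrac2\kappa,\qquad
\|u\|_{z'}\geq\frac{\delta(z')}\delta\geq\frac{\kappa\Lambda}2.$$

We claim that, for $\Lambda$ large and independent of $z$, every $\xi\in E^*$
with $\xi(p)=0$ satisfies $\|\xi\|_{z'}\leq\|\xi\|_z/8$. If not, take
counterexamples with $\Lambda\to\infty$, and good bases at $z'$ and at $z$. The
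maps converting the first coordinates into the second are bounded, and their
inverses are not. They do not contract $p$, which has norm one at both points.
By corollary \ref{cor:rank}, their limit has rank one and its image is the
limit of $p$. So its transpose kills all forms vanishing there. This
contradicts the choice of the counterexamples.

Fix such a $\Lambda$, also larger than $10/\kappa$. For $\zeta\in Q_{2R}(z)$,
the claim applied to $\zeta-\zeta_z$ gives
$\|\zeta\|_{z'}\leq2/\kappa+(2R+1)/8$. Now take $z^+\in Z$ with
$z'\in B(z^+)$, $R_0=6/\kappa$ and $\delta_0=1/\Lambda$.
\end{proof}

\begin{lemma}\label{lem:overlap}
For every $R$, the sets $S_R(z)$, $z\in Z$, have bounded overlap.
\end{lemma}
\begin{proof}
Otherwise, by \eqref{eq:count}, there are $\zeta_j\in S_R(z_j)\cap S_R(z_j')$
with $z_j,z_j'$ not $j$-close. As $p$ has norm one at both points, corollary
\ref{cor:rank} applies to good bases at $z_j$ and $z_j'$. For $i=1,2$, the
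limits of $p$ and $\zeta_j$ are $p_i\in X_i$ and $\zeta^i\notin K_i$, with
$\zeta^i(p_i)=1$. If $\zeta^2\circ A\neq0$, then $\zeta^1=\ker A\in K_1$, which
is false. So $y_2\in\zeta^2$, and $p_2\neq y_2$. By symmetry $p_1\neq y_1$. But
then $p_1\notin\ker A$, so $p_2=Ap_1=y_2$, a contradiction.
\end{proof}

Let $V$ be the upper regularization of the Siciak extremal function of
$K\subset\A$. It is plurisubharmonic, nonnegative, and zero in the interior of
$K$. Polynomials $q$ of degree at most $k$ satisfy $|q|\leq e^{kV}\max_K|q|$.
Let $G$ be the pluricomplex Green function of $\Omega$ with pole at $0$. As
$\Omega$ is bounded and hyperconvex, $G$ tends to $0$ at $\partial\Omega$. See
\cite{Kl} for these facts.

Part (a) of the next lemma is one inequality in Lempert's duality between $G$
and $V$, known for smooth strongly linearly convex domains \cite{Le1}. Part (b)
is a consequence of the method of Berndtsson and Lempert \cite{BL}; see
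\cite{Ch} for related estimates.

\begin{lemma}\label{lem:green}
\textup{(a)} If $z\in\Omega$, $\zeta\in\A$ and $\zeta(z)=0$, then
$V(\zeta)\geq-G(z)$.

\textup{(b)} There is a holomorphic function $f$ on $\Omega$ with $f(0)=1$ and
$\int_{\{G\geq-\varepsilon\}}|f|^2\leq C\varepsilon$ for all $\varepsilon>0$.
\end{lemma}
\begin{proof}
(a) Let $\Omega_1\Subset\Omega$ be a domain containing $0$ and $z$, with Green
function $G_1$. On the functions in $H^\infty(\Omega_1)$ vanishing to order $k$
at $0$, evaluation at $z$ has norm at most $e^{kG_1(z)}$. By the Hahn--Banach
theorem there is a linear functional $T$, depending only on the Taylor
coefficients at $0$ of order less than $k$, such that
$|h(z)-Th|\leq e^{kG_1(z)}\|h\|_\infty$ for all $h\in H^\infty(\Omega_1)$.
Apply this to $h(w)=1/(1-a\cdot w)$, $a\in K$. These functions are uniformly
bounded on $\Omega_1$, and $Th=P(a)$ is a polynomial of degree less than $k$.
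So $q(a)=1-(1-a\cdot z)P(a)$ has degree at most $k$, equals $1$ at $\zeta$, and
satisfies $|q|\leq Ce^{kG_1(z)}$ on $K$. Letting $k\to\infty$ gives
$V(\zeta)\geq-G_1(z)$. Finally $G_1\downarrow G$ as $\Omega_1\uparrow\Omega$.

(b) Let $\beta(t)$ be the value at $(0,0)$ of the Bergman kernel of $\{G<t\}$.
By Berndtsson's theorem \cite{Be}, the logarithm of the Bergman kernel on the
diagonal of the fibers of a pseudoconvex domain is plurisubharmonic. Applied to
$\{(\tau,z):G(z)<\Re\tau\}$, it shows that $\log\beta$ is convex. Since
$\log\beta(t)+2nt$ is bounded above as $t\to-\infty$, it is nondecreasing. Let
$f$ have minimal $L^2(\Omega)$ norm subject to $f(0)=1$. Then
$$\int_\Omega|f|^2=\frac1{\beta(0)},\qquad
\int_{\{G<-\varepsilon\}}|f|^2\geq\frac1{\beta(-\varepsilon)}
\geq\frac{e^{-2n\varepsilon}}{\beta(0)}.\qedhere$$
\end{proof}

Put $v(z)=\sup_{Q_{R_0}(z)}V$ and $\omega(z)=v(z)\sigma(z)$.

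\begin{proposition}\label{prop:diverge}
$\sum_{z\in Z}\omega(z)=\infty$.
\end{proposition}
\begin{proof}
Let $J_\varepsilon$ be the set of $z\in Z$ such that $B(z)$ meets
$\{G<-\varepsilon\}$. These sets are finite and increase to $Z$ as
$\varepsilon\downarrow0$. Let $I_\varepsilon$ be the set of
$z\in Z\setminus J_\varepsilon$ such that $B(z)$ meets $B(z_1)$ for some
$z_1\in J_\varepsilon$. For small $\varepsilon$, $\delta$ is uniformly small on
$I_\varepsilon$. The function $\chi=\sum_{z\in J_\varepsilon}\psi_z$ has
compact support and equals $1$ near $0$. The support of $d\chi$ is covered by
the sets $B(z)$, $z\in I_\varepsilon$.

Let $a_z\in\C^n$ be the coordinate of $\zeta_z$. For $w\in B(z)$ we have
$|1-a_z\cdot w|\leq2\delta(z)$. So the $(1,0)$-form
$$s=\sum_{z}\psi_z(w)\,\frac{a_z\cdot dw}{a_z\cdot w}$$
is smooth near the support of $d\chi$, and its contraction with the vector $w$
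is $1$. With $f$ as in lemma \ref{lem:green}, the Cauchy--Fantappi\`e formula
(see \cite[ch.~IV]{Ra}) gives
$$1=f(0)=c_n\int f\,\bar\partial\chi\wedge s\wedge(\bar\partial s)^{n-1},$$
where $c_n$ depends only on $n$. Use affine coordinates in which $B(z)$ is
comparable to the unit ball. As $\|\zeta_z\|_z=1$, the coefficients of $s$ and
$\bar\partial s$ on $B(z)$ are $O(\delta(z))$, and those of $\bar\partial\chi$
are $O(1)$. By the Cauchy--Schwarz inequality,
$$1\leq C\sum_{z\in I_\varepsilon}\frac{\delta(z)^n}{\mathrm{vol}\,B(z)}
\int_{B(z)}|f|\leq C\Bigl(\sum_{z\in I_\varepsilon}\sigma(z)\Bigr)^{1/2}
\Bigl(\sum_{z\in I_\varepsilon}\int_{B(z)}|f|^2\Bigr)^{1/2}.$$
These sets $B(z)$ lie in $\{G\geq-\varepsilon\}$ and have bounded overlap.
Hence $\varepsilon\sum_{I_\varepsilon}\sigma\geq1/C$, with $C$ independent of
$\varepsilon$.

If $z\in I_\varepsilon$, there is a point $z'$ in a neighboring set $B(z_1)$
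with $G(z')<-\varepsilon$. It satisfies $|\zeta_z(z')|\leq2\delta(z)$. The
hyperplane
$$\frac{\zeta_z-\zeta_z(z')H}{1-\zeta_z(z')}$$
contains $z'$ and belongs to $Q_6(z)$. By lemma \ref{lem:green}(a),
$v(z)\geq\varepsilon$. Thus $\sum_{I_\varepsilon}\omega\geq1/C$. Since
$I_\varepsilon$ leaves every finite set as $\varepsilon\to0$, the series
diverges.
\end{proof}

When $\delta(z)\leq1/2$, the pair $e_0=u(z)$, $e_1=p$ is good for
$\|\cdot\|_z$, as one sees by evaluating the unit forms $\delta(z)H$ and
$\zeta_z$ on it. Complete it to a good basis, and subtract bounded multiples of
$e_0$ so that $e_2,\dots,e_n\in\ker H$. We get coordinates
$$c=\zeta(e_0),\qquad b=(\zeta(e_2),\dots,\zeta(e_n))$$
on $\A$, in which $H=(1/\delta(z),0)$ and the sets $Q_R(z)$ are comparable to
the balls of radius $R$, for $R\geq2$. We call the lines $\{b=\mathrm{const}\}$
\nuovo{vertical}.

\begin{proposition}\label{prop:limit}
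There are points $z_j\in Z$ with $\delta(z_j)\to0$ for which, in these
coordinates, $(\overline\Omega,K)$ converges to a spanning pair $(X,K')$ with
$K'$ proper, and $V/v(z_j)$ converges in $L^1_{\mathrm{loc}}$ to a
plurisubharmonic function $W\geq0$ such that
\begin{enumerate}
\item $W\not\equiv0$, and $W$ has polynomial growth;
\item $W=0$ on $X^*\cap\A$;
\item $\partial^2W/\partial c\,\partial\bar c=0$ on $O=\A\setminus K'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Iterating lemma \ref{lem:parent} gives each $z\in Z$ a finite chain
$z^{(0)}=z$, $z^{(1)}=z^+$, \dots, which stops when $\delta\geq\delta_0$. Its
length tends to infinity as $\delta(z)\to0$. By \eqref{eq:count}, the map
$z\mapsto z^+$ is at most $N$-to-one for some $N$. Call $z$ \nuovo{tempered} if
$\omega(z^{(k)})\leq(2N)^k\omega(z)$ along its chain. For any $z$, if $k$
maximizes $(2N)^{-k}\omega(z^{(k)})$, then $z^{(k)}$ is tempered and
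$\omega(z)\leq(2N)^{-k}\omega(z^{(k)})$. Hence
$$2\sum_{z\text{ tempered}}\omega(z)\geq\sum_{z\in Z}\omega(z)=\infty.$$

Consider the positive Radon measure
$$\nu=\sum_{k,l}a_k\bar a_l\,\frac{\partial^2V}{\partial a_k\partial\bar a_l}$$
on $\A$. For fixed $j$ the sets $S_j(z)$ lie in a bounded set, so
$\sum_z\nu(S_j(z))<\infty$ by lemma \ref{lem:overlap}. Therefore there is a
tempered point $z_j$ with
\begin{equation}\label{eq:small}
\delta(z_j)<1/j,\qquad\omega(z_j)>0,\qquad
\nu(S_j(z_j))\leq\omega(z_j)/j.
\end{equation}

Put $W_j=V/v(z_j)$. Since $\sigma(z^+)$ is comparable to $\sigma(z)$, there is
a constant $M$ with $v(z_j^{(k)})\leq M^kv(z_j)$. Since
$Q_{2^kR_0}(z_j)\subset Q_{R_0}(z_j^{(k)})$, we get $W_j\leq M^k$ on
$Q_{2^kR_0}(z_j)$ along the whole chain. So $W_j$ subconverges to a function
$W$ of polynomial growth. As $\sup W_j=1$ on $Q_{R_0}(z_j)$, Hartogs' lemma
gives $W\not\equiv0$. A compact subset of $X^*$ lies in the interior of $K$ for
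large $j$, and this proves (2).

Write $\delta=\delta(z_j)$ and $\Delta=|\det(e_0,\dots,e_n)|^2$. The vectors
$e_1-\delta e_0,e_2,\dots,e_n$ form a good basis of $\ker H$, so $\sigma(z_j)$
is comparable to $1/(\delta^2\Delta)$. Lebesgue measure in $a$ is
$\Delta^{-1}$ times Lebesgue measure in $(c,b)$. The vector field
$\sum a_k\partial_{a_k}$ equals $\delta^{-1}Y_j$, where
$$Y_j=(\delta c-1)\partial_c+\delta\, b\cdot\partial_b\longrightarrow
-\partial_c.$$
So $\nu/\omega(z_j)$ is comparable to the Levi form of $W_j$ evaluated on
$Y_j$, viewed as a measure in the coordinates $(c,b)$. Every compact subset of
$O$ lies in $S_j(z_j)$ for large $j$. Now \eqref{eq:small} gives (3).
\end{proof}

\begin{theorem}\label{thm:nonecks}
If $\Omega$ has no thin necks, the proper limit $K'$ of proposition
\ref{prop:limit} satisfies the hypothesis of lemma \ref{lem:convex}.
\end{theorem}
\begin{proof}
In the limit coordinates $p=e_1\in X$. The forms $\delta(z_j)H$ converge to the
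coordinate form $\gamma=x_0\in K'$, which is the common point at infinity of
the vertical lines. By proposition \ref{prop:strict}, $X\cap\gamma=\{p\}$. By
lemma \ref{lem:good}, $O$ contains a set $\{|c|<\eta(1+|b|)\}$ with $\eta>0$.

\emph{$W$ vanishes on $K'\cap\A$.} Let $\zeta\in K'\cap\A$. By lemma
\ref{lem:fat}(b), on every circle centered at $0$ there is $t$ with
\begin{equation}\label{eq:away}
|\zeta(y)+t\gamma(y)|\geq\kappa|t||\gamma(y)|,\qquad y\in X.
\end{equation}
If $|s-t|<\kappa|t|$, a point of $X$ on $\zeta+s\gamma$ would lie on $\gamma$,
so it would be $p$. But $\zeta(p)=1$. Hence $\zeta+s\gamma\in X^*$ and $W$
vanishes there. Thus $W=0$ on a fixed fraction of each vertical disc centered
at $\zeta$. The submean inequality and upper semicontinuity give $W(\zeta)=0$.
In particular $W$ is continuous at $\zeta$.

\emph{Every vertical line meets $X^*\cap\A$.} Let $\xi(p)=0$, and let
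$|t|\to\infty$ through values satisfying \eqref{eq:away}. Suppose that each
$\zeta+\xi+t\gamma$ vanishes at a unit vector $y_t\in X$. Then
$\kappa|t||\gamma(y_t)|\leq|\xi(y_t)|$. So $\gamma(y_t)\to0$ and $y_t\to p$ in
$\pro$. Hence $\xi(y_t)\to0$, $t\gamma(y_t)\to0$, and finally
$\zeta(y_t)\to0$. This contradicts $\zeta(p)=1$. Note that $X^*$ is open and
contained in $K'$.

\emph{$O$ is connected.} A hyperplane outside $K'$ meets the rescalings of
$\Omega$ for large $j$, so it belongs to $\ann(y)$ for some $y\in X$. By
proposition \ref{prop:strict}, $\ann(y)\setminus K'$ is a projective hyperplane
with at most one point removed. As $n\geq2$, it is connected and it meets
$\ann(e_0)$, which misses $K'$. So $\pro^*\setminus K'$ is connected, and so is
$O$.

\emph{$h=\partial W/\partial c$ is a nonzero polynomial on $O$.} The Levi form
of $W$ is positive, and its $c\bar c$ entry vanishes on $O$. So the whole
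corresponding row vanishes, and $h$ is holomorphic on $O$. By the gradient
estimate for harmonic functions on vertical discs, $h$ has polynomial growth on
$\{|c|<\eta(1+|b|)/2\}$. This set contains an open cone of complex lines
through $0$. By Liouville's theorem, the homogeneous Taylor terms of $h$ at $0$
of high degree vanish on this cone, hence identically. As $O$ is connected, $h$
is a polynomial on all of $O$.

Let $F$ be a polynomial with $\partial F/\partial c=2h$. Denote by
$O_b\subset\C$ the vertical slice of $O$. It contains $0$ and is not all of
$\C$. On each component $O'$ of $O_b$ we have $W=\Re F+\mathrm{const}$, and
$W\to0$ at $\partial O'$. Since $W\not\equiv0$, it follows that $h\not\equiv0$.

\emph{If $h(\cdot,b)\not\equiv0$, it has no zeros in $O_b$.} Suppose that $c_0$
is a zero in a component $O'$. Choose a ray from $F(c_0,b)$, along which the
real part increases, containing no other critical value of $F(\cdot,b)$. It has
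two lifts starting at $c_0$ and going to infinity, which meet only at $c_0$.
Along them $W$ increases, so they stay in $O'$. Together with $\gamma$ they
form a Jordan curve in the projective vertical line, and this curve meets $K'$
only at $\gamma$.

The proper map $F(\cdot,b)$ sends the boundary of each side of the curve into
the ray. So the image of each side contains the complement of the ray, where
the real part is unbounded below. As $W\geq0$, neither side is contained in
$O'$. So each side contains a point of $\partial O'\subset K'$. Apply lemma
\ref{lem:fat}(a) to these two points and to the Jordan curve. We get a disc in
$K'$ centered on the curve, a contradiction.

\emph{$h$ is constant.} Let $q$ be an irreducible factor of $h$. It has a zero
in the open cone considered above, since otherwise it would be constant on the
lines of the cone. So a nonempty open part of $\{q=0\}$ lies in $O$. At its
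points $h(\cdot,b)\equiv0$, by the previous step. Hence $q$ divides all the
coefficients of $h$ as a polynomial in $c$, and $q$ does not depend on $c$.
Therefore $h=h(b)$, and when $h(b)\neq0$,
$$O_b=\{c:\Re(h(b)c)>\mathrm{const}\}.$$
Given $b_0$, there is $c_0$ such that $(c_0,b)\in X^*\subset K'$ for all $b$
near $b_0$. Since $0\in O_b$, we get $\Re(h(b)c_0)\leq0$ for these $b$, and
$c_0\neq0$. By the open mapping theorem $h(b_0)\neq0$. So the polynomial $h$
has no zeros, and it is constant.

Thus all the $O_b$ are half-planes with the same direction. This means that
$K'\cap\A$ is invariant under addition of real multiples of $i\bar h\gamma$.
So the hypothesis of lemma \ref{lem:convex} holds, with $y=p$.
\end{proof}

\section{Compact quotients of $\C$-convex domains}\label{sec:quotients}

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $\Omega\subset\CP^n$ be a Kobayashi hyperbolic
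$\C$-convex domain. Then $\Omega$ has a rescaling limit which, in a suitable
affine chart, is convex, contains no complex line, and is invariant under a
real one-parameter group of translations.
\end{theorem}
\begin{proof}
Apply lemma \ref{lem:convex} to the limit given by theorem \ref{thm:necks} or
by theorem \ref{thm:nonecks}.
\end{proof}

The hypothesis $n\geq2$ is necessary. Let $\Omega\subset\CP^1$ be a component
of the domain of discontinuity of a quasi-Fuchsian closed surface group which
is not Fuchsian. By cocompactness, all its rescaling limits are M\"obius images
of $\Omega$. None is convex, since $\partial\Omega$ has Hausdorff dimension
greater than one \cite{Bo}.

The next statement follows by Frankel's rescaling argument \cite{Fr}. We
include the proof in our setting.

\begin{corollary}\label{cor:convex}
Let $\Omega\subset\CP^n$ be a hyperbolic $\C$-convex domain such that
$\Omega/\aut(\Omega)$ is compact. Then $\Omega$ is biholomorphic to a convex
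domain containing no complex line, and $\aut(\Omega)$ is not discrete.
\end{corollary}
\begin{proof}
For $n=1$ this is the Riemann mapping theorem. For $n\geq2$ it is enough, by
theorem \ref{thm:main}, to show that $\Omega$ is biholomorphic to each of its
rescaling limits $\Omega'$. Let $K'=\lim g_jK$ be the corresponding proper
limit, and let $o\in\Omega'$. Choose $\varphi_j\in\aut(\Omega)$ and
$q_j\to q\in\Omega$ such that $\Phi_j=g_j\circ\varphi_j$ sends $q_j$ to $o$.

Choose independent $\zeta_0,\dots,\zeta_n\in K'$. Composing the $g_j$ with maps
tending to the identity, we may assume that these hyperplanes belong to all the
sets $g_jK$. These sets are connected along lines, so on $g_j\Omega$ each
coordinate $\zeta_i/\zeta_0$ omits $0$, $\infty$ and a point of the unit
circle. By Montel's theorem $\Phi_j$ subconverges to a holomorphic map $\Phi$
with $\Phi(q)=o$. By Hurwitz's theorem $\Phi(\Omega)$ misses every element of
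$K'$, so $\Phi(\Omega)\subset\Omega'$. The inverses $\Phi_j^{-1}$ are
eventually defined on each compact subset of $\Omega'$. As $\Omega$ is taut,
they subconverge to a map $\Omega'\to\Omega$, which is the inverse of $\Phi$.
\end{proof}

\begin{theorem}\label{thm:symmetric}
Let $\Omega\subset\CP^n$ be a Kobayashi hyperbolic $\C$-convex domain, for
example a bounded $\C$-convex domain in $\C^n$. If a discrete group of
biholomorphisms acts freely on $\Omega$ with compact quotient, then $\Omega$ is
biholomorphic to a bounded symmetric domain.
\end{theorem}
\begin{proof}
Frankel's theorem \cite[thm.~1]{Fr} states that a hyperbolic convex domain in
$\C^n$, on which a discrete group of biholomorphisms acts freely and
cocompactly, is biholomorphic to a bounded symmetric domain. It applies to the
convex domain given by corollary \ref{cor:convex}.
\end{proof}

\begin{corollary}
A compact complex manifold is locally Hermitian symmetric of noncompact type if
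and only if its universal cover is biholomorphic to a $\C$-convex domain in
$\C^n$ containing no complex line.
\end{corollary}
\begin{proof}
One implication is theorem \ref{thm:symmetric}. For the other, recall that the
Harish-Chandra realization of a bounded symmetric domain is convex.
\end{proof}

For example, the negatively curved surfaces of Mostow and Siu \cite{MS} are
hyperbolic and not locally symmetric. So their universal covers are not
biholomorphic to any $\C$-convex domain.

\end{document}
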